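\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\renewcommand{\theenumi}{\roman{enumi}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Leb}{\operatorname{Leb}}

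\title[Smoothness of physical measures]{Sharp smoothness of physical measures for mostly expanding diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The physical measure of a transitive mostly expanding diffeomorphism $f$ is known to vary continuously with $f$. We show that the dependence is H\"older, and that along smooth families it is of class $C^s$ for every $s$ below an explicit exponent $\theta(f)\in(0,\infty]$. In particular, linear response holds on the open set where $\theta>1$. The results extend to several physical measures, and to attractors whose center has a mostly expanding part and a mostly contracting part.

In this class the exponent is optimal, whatever its value. For each $\theta<1$ it is already optimal for a transitive mostly expanding diffeomorphism of $\T^4$, at which linear response therefore fails.
\end{abstract}

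\maketitle

\section{Introduction}\label{sec:intro}

This paper is about the regularity of physical measures as functions of a partially hyperbolic diffeomorphism $f$ of a closed manifold $M$. An invariant probability $\mu$ is \emph{physical} if its basin
\[
B(\mu)=\Big\{x:\ \frac1n\sum_{j=0}^{n-1}\delta_{f^j(x)}\to\mu\Big\}
\]
has positive volume. It is a \emph{Gibbs $u$-state} if its conditional measures on strong unstable leaves are absolutely continuous. Following \cite{AV18}, a diffeomorphism with a partially hyperbolic splitting $TM=E^s\oplus E^c\oplus E^u$ is \emph{mostly expanding} if every Gibbs $u$-state has only positive Lyapunov exponents along $E^c$. This is a robust form of the condition in \cite{ABV}. Our starting point is the following result of Andersson and V\'asquez.

\begin{theorem}[\cite{AV20}]\label{thm:AV}
Near a transitive mostly expanding $C^r$ diffeomorphism, $r>1$, each diffeomorphism $g$ has exactly one physical measure $\mu_g$, and $g\mapsto\mu_g$ is weak* continuous.
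\end{theorem}

They also treat the case of several physical measures. Yang \cite{Y} obtained continuity for the $C^1$ topology, and Mi and Cao \cite{MC} extended this to centers having both a mostly expanding and a mostly contracting part. These results give no modulus of continuity. We ask how smooth $g\mapsto\mu_g$ is, and in particular whether it is differentiable, a property known as \emph{linear response}.

We work in the larger class, and allow attractors. Let $U_0$ be open with $f(\overline{U_0})\subset U_0$; the case $U_0=M$ is included. Suppose that $\Lambda=\bigcap_{n\ge0}f^n(U_0)$ has a dominated splitting
\begin{equation}\label{splitting}
T_\Lambda M=E^{cs}\oplus E^c\oplus E^u,\qquad E^{cu}:=E^c\oplus E^u,
\end{equation}
where $E^u$ is uniformly expanded and $E^c$ may be trivial. We say that $f$ has \emph{mixed center} if all exponents of all Gibbs $u$-states are positive along $E^{cu}$ and negative along $E^{cs}$. Mostly expanding maps are the case $E^{cs}=E^s$, and \emph{mostly contracting} maps \cite{BV} are the case $E^c=0$. Only physical measures supported in $U_0$ are considered.

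The answer is governed by one number. For $\psi\in C^0(\Lambda)$ put
\[
\cP(\psi)=\limsup_{n\to\infty}\frac1n\log\ \sup_{x\in\Lambda}\int_{W^u_1(x)}\exp\Big(\sum_{j=0}^{n-1}\psi\circ f^j\Big)\,d\vol,
\]
where $W^u_1(x)$ is the unit ball about $x$ in its strong unstable leaf. Let
\[
\psi^{cu}_\ell=\frac1\ell\log\|(Df^\ell|E^{cu})^{-1}\|,\qquad
\psi^{cs}_\ell=\frac1\ell\log\|Df^\ell|E^{cs}\|,
\]
and define the \emph{critical exponent}
\[
\theta(f)=\sup\big\{s>0:\ \cP(s\psi^{cu}_\ell)<0\text{ and }\cP(s\psi^{cs}_\ell)<0\text{ for some }\ell\ge1\big\},
\]
with $\sup\emptyset=0$. It is the order up to which hyperbolicity holds in the sense of moments along unstable leaves. We shall see that $\theta(f)>0$ exactly when $f$ has mixed center, and that $\theta$ is lower semicontinuous. For a hyperbolic attractor, $\theta=\infty$.

For a signed measure $\sigma$ let $|\sigma|_w=\sup\{\int\varphi\,d\sigma:\|\varphi\|_{C^1}\le1\}$. On probabilities this gives a distance equivalent to the Wasserstein distance. Throughout, $0<\alpha\le1$, and $C^{1+\alpha}$ means $C^2$ when $\alpha=1$. Neighborhoods of $f$ are taken in the $C^{1+\alpha}$ topology. We begin with the case of one physical measure.

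\begin{maintheorem}\label{thmA}
Let $f$ be a $C^{1+\alpha}$ diffeomorphism with mixed center and a unique physical measure, for instance a transitive mostly expanding one. Then each $g$ near $f$ has a unique physical measure $\mu_g$, and the following hold.
\begin{enumerate}
\item For every $\beta<\alpha\min\{\theta(f),1\}$ there is $C>0$ such that
\[
|\mu_g-\mu_{g'}|_w\le C\,d_{C^1}(g,g')^\beta
\]
for all $g,g'$ in some neighborhood of $f$.
\item Let $k\ge1$ be an integer, let $(t,x)\mapsto f_t(x)$ be $C^{k+1}$ with $f_0=f$, and let $\varphi\in C^k(M)$. For every $s<\min\{\theta(f),k\}$, the function
\[
F(t)=\int\varphi\,d\mu_{f_t}
\]
is of class $C^s$ near $t=0$.
\item If moreover $\min\{\theta(f),k\}>1$, and $X=\partial_tf_t|_{t=0}\circ f^{-1}$, then
\[
F'(0)=\sum_{n=0}^\infty\int D(\varphi\circ f^n)\,X\,d\mu_f ,
\]
in the sense that $F'(0)$ is a limit of convex combinations of partial sums whose orders tend to infinity.
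\end{enumerate}
\end{maintheorem}

The same regularity holds for several physical measures, as long as none of them is lost.

\begin{maintheorem}\label{thmB}
Let $f$ be a $C^{1+\alpha}$ diffeomorphism with mixed center and $q$ physical measures. Each $g$ near $f$ has at most $q$ physical measures. On the set $\cC$ of those $g$ having exactly $q$, they can be numbered so that every map $g\mapsto\mu_i(g)$ satisfies \textup{(i)} and \textup{(ii)} of Theorem~\ref{thmA}, for $g,g',f_t\in\cC$.
\end{maintheorem}

With no assumption on their number, we get a H\"older form of weak statistical stability.

\begin{maintheorem}\label{thmC}
Let $f$ be a $C^{1+\alpha}$ diffeomorphism with mixed center, and let $\beta<\alpha\min\{\theta(f),1\}$. There is $C>0$ such that, for $g$ near $f$, every physical measure of $g$ is within $|\cdot|_w$-distance $C\,d_{C^1}(f,g)^\beta$ of the convex hull of the physical measures of $f$.
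\end{maintheorem}

The restriction $s<\theta(f)$ cannot be replaced by any larger bound in terms of $\theta(f)$.

\begin{maintheorem}\label{thmD}
\begin{enumerate}
\item For every $\theta\in(0,\infty)$ there are a $C^\infty$ family $f_t$ on $\T^3$ and $\varphi\in C^\infty(\T^3)$ with the following properties. The map $f_0$ has a mostly contracting attractor with a unique physical measure, $\theta(f_0)=\theta$, and $F$ is not $C^s$ near $0$ for any $s>\theta$.
\item For every $\theta\in(0,1)$ there is a $C^\infty$ family $f_t$ on $\T^4$ with the following properties. The map $f_0$ is transitive and mostly expanding, $\theta(f_0)=\theta$, and for a residual set of $\varphi\in C^\infty(\T^4)$ the difference $F(t)-F(0)$ is not $O(|t|^s)$ for any $s>\theta$.
\end{enumerate}
\end{maintheorem}

Thus $\theta=1$ is the threshold for linear response, already in the setting of Theorem~\ref{thm:AV}. Three points are left open: the endpoint $s=\theta(f)$, the best H\"older exponent when $\alpha<1$, and whether the examples with $\theta\ge1$ can be taken mostly expanding. Particular families may of course be smoother than $\theta(f)$ guarantees.

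Let us compare with earlier work. For hyperbolic attractors, differentiability and the series in Theorem~\ref{thmA}(iii) are due to Ruelle \cite{R}; see \cite{GL} for higher derivatives. Dolgopyat \cite{D04} proved differentiability at certain rapidly mixing maps with isometric center. In \cite{D00} he proved H\"older dependence for a class of mostly contracting maps in dimension three, and asked whether the dependence is smooth. Zhang \cite{Z} constructed mostly contracting maps at which the H\"older exponent is arbitrarily small. Theorem~\ref{thmD}(i) is a version of that phenomenon with a prescribed exponent, while Theorem~\ref{thmA} gives a positive answer to Dolgopyat's question up to order $\theta(f)$. Fu \cite{Fu} obtained both linear response and its failure for affine iterated function systems that contract on average. The critical exponent is an analogue of Kesten's tail exponent for random recursions \cite{K}, and exponential estimates along unstable leaves have been used before to prove mixing \cite{D00,Y}. We know of no earlier modulus of continuity for general mostly expanding maps, and of no earlier failure of linear response among them.

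The proof uses no Markov structure and no mixing hypothesis. It has four steps.
\begin{enumerate}
\item For $s<\theta(f)$, the failure of hyperbolicity along an orbit segment has exponentially small $s$-th moment, for all sequences of maps near $f$ (Proposition~\ref{prop:moment}).
\item We differentiate averages at time $N$ by moving the initial point so as to shadow the original orbit, and integrating by parts. Their $C^s$ norms grow only polynomially in $N$ (Proposition~\ref{prop:higher}). Writing the response as a shadowing term plus a divergence goes back to \cite{R,D04}; see also \cite{NT}. The repeated integration by parts is modelled on Malliavin calculus.
\item The same computation shows that inserting noise at one instant has a small effect, uniformly in $N$. A Doeblin argument, in the spirit of the asymptotic strong Feller property of \cite{HM}, then gives superpolynomial convergence of suitable time averages, uniformly near $f$ (Theorem~\ref{thm:rate}).
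\item We interpolate between (ii) and (iii). Playing a growth bound against a rate of convergence is a familiar device; compare \cite{KL}.
\end{enumerate}

There are open sets of non-hyperbolic maps to which Theorem~\ref{thmA}(iii) applies. Ma\~n\'e's derived from Anosov diffeomorphisms are obtained by perturbing a mostly expanding map $f$ that contracts no center vector \cite[Section~3]{Y}. In a metric making $E^c$ and $E^u$ orthogonal we have $\psi^{cu}_\ell\le0$ for large $\ell$, so $\cP(s\psi^{cu}_\ell)$ is nonincreasing in $s$ and $\theta(f)=\infty$. By semicontinuity, Ma\~n\'e's examples close enough to $f$ have response of any prescribed order. Section~\ref{sec:examples} gives mostly expanding maps with every value of $\theta$ in $(0,\infty)$.

\section{Background}\label{sec:background}

\subsection{Gibbs $u$-states and physical measures}

Let $m$ be the volume on $M$, and let $d=\dim M$. We write $\|\sigma\|$ for the total variation norm. The letter $C$ denotes constants that may change from line to line.

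We use three standard facts; see \cite{PS} and \cite[Section~11.2]{BDV}. The Gibbs $u$-states form a compact set. An invariant probability that is absolutely continuous with respect to a Gibbs $u$-state is a Gibbs $u$-state. Finally, if $m_n$ is the normalized volume on $W^u_1(x_n)$, $x_n\in\Lambda$, then every accumulation point of $\frac1n\sum_{j<n}f^j_*m_n$ is a Gibbs $u$-state.

\begin{theorem}[{\cite[Theorem~A]{MCY}, \cite[Theorem~A]{CM}}]\label{thm:finite}
A $C^{1+\alpha}$ diffeomorphism with mixed center has finitely many physical measures. They are ergodic, and their basins cover $m$-almost all of $U_0$.
\end{theorem}

The statement for attractors in \cite{CM} includes a uniformly contracted bundle. One can always be added by taking the product with a strong sink.

If $g$ has mixed center and physical measures $\mu_i$, we denote their convex hull by $\Delta(g)$. For a signed measure $\sigma$ carried by the basins, let
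\[
\Pi_g\sigma=\lim_{T\to\infty}\frac1T\sum_{j=1}^Tg^j_*\sigma=\sum_i\sigma(B(\mu_i))\,\mu_i .
\]
This applies to absolutely continuous measures on $U_0$, and to $\chi\mu$ for $\mu\in\Delta(g)$ and $\chi$ bounded. Clearly $\|\Pi_g\sigma\|\le\|\sigma\|$.

\subsection{The critical exponent}

The functional $\cP$ is monotone and convex, is unchanged by adding a coboundary, and satisfies $\cP(0)=0$ and $\cP(\psi+c)=\cP(\psi)+c$. Both sequences $\psi_\ell$ satisfy $\psi_{n\ell}\le\frac1n\sum_{i<n}\psi_\ell\circ f^{i\ell}$. Hence the condition defining $\theta(f)$ holds for every $0<s<\theta(f)$, and it persists when $\ell$ is replaced by a multiple. A change of continuous metric alters $\psi_\ell$ by $O(1/\ell)$, so $\theta(f)$ does not depend on the metric.

\subsection{Smoothing of measures and maps}\label{ssec:smoothing}

Embed $M$ in a Euclidean space, and let $\pi$ be the nearest point projection onto $M$. Let $\omega$ be a random vector with a smooth compactly supported density. For small $\delta$, the \emph{noise map} $x\mapsto\pi(x+\delta\omega)$ is a diffeomorphism of $M$ that is $O(\delta)$-close to the identity in every $C^k$ norm. Let $S_\delta$ be the expectation of its push-forward operator.

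The operator $S_\delta$ has a smooth kernel $\kappa_\delta(x,y)$ with respect to $m$. It vanishes for $d(x,y)>C\delta$, is bounded by $C\delta^{-d}$, and has first derivatives bounded by $C\delta^{-d-1}$. Therefore
\begin{equation}\label{smoothing}
\|S_\delta\sigma\|\le C\delta^{-1}|\sigma|_w,\qquad |S_\delta\sigma-\sigma|_w\le C\delta\|\sigma\|.
\end{equation}
Also, $\|S_\delta\sigma-\sigma\|\to0$ as $\delta\to0$ if $\sigma\ll m$.

Let $g,g'$ lie in a bounded set of $C^{1+\alpha}$ maps. Convolution at scale $\tau$ in charts, followed by $\pi$, gives smooth maps $g^{[\tau]}$ that are bounded in $C^{1+\alpha}$ and satisfy
\begin{equation}\label{mollify}
\begin{gathered}
d_{C^0}(g^{[\tau]},g)\le C\tau,\qquad d_{C^1}(g^{[\tau]},g)\le C\tau^\alpha,\qquad \|g^{[\tau]}\|_{C^2}\le C\tau^{\alpha-1},\\
d_{C^1}(g^{[\tau]},g'^{[\tau]})\le C\,d_{C^1}(g,g').
\end{gathered}
\end{equation}
The \emph{segment} between nearby maps $g,g'$ is the family $\pi\circ((1-t)g+tg')$, $0\le t\le1$.

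\section{Uniform estimates over finite time}\label{sec:finite}

\subsection{Moment bounds}

Let $f$ be $C^{1+\alpha}$ with a splitting \eqref{splitting}. We use an adapted metric \cite{G}, extend the bundles continuously near $\Lambda$, and consider narrow cone fields around $E^u$, $E^{cu}$ and $E^{cs}$.

Fix $H$ large enough to bound the $C^{1+\alpha}$ norms of the maps near $f$, of their smoothings, and of segments between these. Call $g$ \emph{admissible} if $\|g\|_{C^{1+\alpha}}\le H$ and $d_{C^1}(g,f)\le\eta$. Given the width of the cones, there are arbitrarily small neighborhoods $U$ of $\Lambda$, and $\eta>0$, with the following properties. Admissible maps send $\overline U$ into $U$. They preserve the $u$- and $cu$-cones, and their inverses preserve the $cs$-cones. They expand the vectors of the $u$-cone by a fixed factor $\lambda_0^{-1}>1$.

For a sequence $g_0,g_1,\dots$ of admissible maps and $x_0\in U$, write $x_{j+1}=g_j(x_j)$ and $\Sigma_n\psi(x_0)=\sum_{j<n}\psi(x_j)$. A \emph{$u$-manifold} is a $C^1$ immersed submanifold $L\subset U$ of dimension $\dim E^u$ tangent to the $u$-cones. Its intrinsic balls are denoted by $B_L$. Fix a small $r_0$. For $\Psi\ge0$, let $\|\Psi\|_u$ be the supremum of $\int_{B_L(y,r_0)}\Psi\,d\vol$ over all $L$ and $y$ such that $B_L(y,2r_0)$ is relatively compact in $L$.

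\begin{lemma}\label{lem:cover}
Let $\psi$ be Lipschitz. If $B_L(x,t+2r_0\lambda_0^n)$ is relatively compact in the $u$-manifold $L$, then
\[
\int_{B_L(x,t)}e^{\Sigma_n\psi}\,\Psi(x_n)\,d\vol\le C_0\|\Psi\|_u\int_{B_L(x,t+r_0\lambda_0^n)}e^{\Sigma_n\psi}\,d\vol .
\]
The constant $C_0$ depends on $\psi$ only through a bound for its Lipschitz constant, and is unaffected by shrinking the cones, $U$ or $\eta$.
\end{lemma}

\begin{proof}
Cover the $n$-th image of $B_L(x,t)$ by intrinsic $r_0$-balls centered in it, with bounded overlap. Their preimages lie in $B_L(x,t+r_0\lambda_0^n)$. Two orbits starting in the same preimage are $2r_0\lambda_0^{n-j}$-close at time $j$. By domination, the angles $\gamma_j$ between their tangent spaces satisfy $\gamma_{j+1}\le\lambda_1\gamma_j+C\lambda_0^{\alpha(n-j)}$ for some $\lambda_1<1$, so $\sum_j\gamma_j\le C$. Hence $e^{\Sigma_n\psi}$ and the Jacobian vary by a bounded factor on each preimage. Change variables in each ball and sum.
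\end{proof}

\begin{lemma}\label{lem:positive}
The map $f$ has mixed center if and only if $\theta(f)>0$.
\end{lemma}

\begin{proof}
Let $\psi_\ell$ stand for either $\psi^{cu}_\ell$ or $\psi^{cs}_\ell$. If $\cP(s\psi_\ell)<0$, then by Borel--Cantelli $\limsup\frac1n\Sigma_n\psi_\ell<0$ almost everywhere on each unstable leaf. By subadditivity, $n\psi_n\le\Sigma_n\psi_\ell+C$. So the exponents of Gibbs $u$-states have the required signs.

Conversely, suppose that $f$ has mixed center. For each Gibbs $u$-state $\mu$ we have $\int\psi_\ell\,d\mu<0$ for large $\ell$. This condition is open in $\mu$ and passes to multiples of $\ell$, so by compactness one $\ell$ works for all $\mu$. Choose $c>0$ and a smooth $\psi\ge\psi_\ell$ with $\int\psi\,d\mu\le-2c$ for all Gibbs $u$-states.

The volume of $\{\Sigma_n\psi>-cn\}\cap W^u_1(x)$ tends to zero uniformly in $x$. Indeed, otherwise we could average the first $n$ iterates of the normalized volume on such sets, and obtain in the limit an invariant probability $\mu$ bounded by a multiple of a Gibbs $u$-state. It would be a Gibbs $u$-state with $\int\psi\,d\mu\ge-c$.

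Let $J_n(s)=\sup_x\int_{W_1^u(x)}e^{s\Sigma_n\psi}d\vol$. The proof of Lemma~\ref{lem:cover}, applied to unstable leaves, gives $J_{n+n'}(s)\le C_1J_n(s)J_{n'}(s)$ for $0\le s\le1$. By the previous paragraph, $\limsup_nJ_n(T/n)\le Ce^{-cT}$ for each $T$. Taking first $T$ and then $n$ large, we get $C_1J_n(s)<1$ for $s=T/n$. Hence $\cP(s\psi_\ell)<0$, and by convexity the same holds for all smaller $s>0$.
\end{proof}

From now on $f$ has mixed center, and \emph{we fix $0<s<\theta(f)$}. Given positive functions $a,b$ and an orbit $(x_j)$, put $W(i,i)=1$ and
\[
W(i,j)=\prod_{i\le l<j}a(x_l)\quad(i<j),\qquad W(i,j)=\prod_{j\le l<i}b(x_l)\quad(i>j).
\]
Let $D^{j\to i}:T_{x_j}M\to T_{x_i}M$ be the derivative of the evolution from time $j$ to time $i$.

\begin{prop}\label{prop:moment}
The cones, $U$ and $\eta$ can be chosen so that there are $\rho<1$ and smooth positive functions $a,b$ on $M$, with $ab\le1$ on $U$, for which every admissible sequence has the following properties.
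\begin{enumerate}
\item If $i\le j$ and $D^{j\to i}v$ is in the $cu$-cone, or if $i\ge j$ and $D^{j\to i}v$ is in the $cs$-cone, then $|D^{j\to i}v|\le CW(i,j)|v|$.
\item Let $K\subset U$ be compact. For every ball $B$ of small radius $\eps$ centered in $K$,
\[
\frac1{m(B)}\int_BW(i,j)^s\,dm\le C\rho^{|i-j|}\big(1+\lambda_0^{\min(i,j)}/\eps\big)^d .
\]
\end{enumerate}
Moreover, every admissible $g$ has $\theta(g)\ge s$. In particular it has mixed center, and $\theta$ is lower semicontinuous.
\end{prop}

\begin{proof}
Choose $\ell$ with $\cP(s\psi^{cu}_\ell)<0$, $\cP(s\psi^{cs}_\ell)<0$ and $\psi^{cu}_\ell+\psi^{cs}_\ell<0$; the last inequality comes from domination. Choose smooth $a,b$ with $\log a>\psi^{cu}_\ell$ and $\log b>\psi^{cs}_\ell$ on $\Lambda$, so close that $\log a$ and $\log b$ satisfy the same three inequalities.

Let the cones, $U$ and $\eta$ be small. Then a block of $\ell$ admissible maps starting at $x$ multiplies the length of a $cu$-vector by at least $a(x)^{-\ell}$. It multiplies the length of a vector that remains in the $cs$-cone by at most $b(x)^\ell$. Cut the time interval into blocks in the $\ell$ possible ways, with bounded remainders, and take the geometric mean of the resulting bounds. This gives (i).

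Let $\psi$ be $s\log a$ or $s\log b$. Let $J_n$ be the supremum of $\|e^{\Sigma_n\psi}\|_u$ over admissible sequences. Choose $n_0$ with $\lambda_0^{n_0}\le\frac12$ such that, for the map $f$,
\[
C_0\sup_{x\in\Lambda}\int_{W^u_1(x)}e^{\Sigma_{n_0}\psi}\,d\vol<\tfrac14 .
\]
As the cones, $U$ and $\eta$ shrink, balls of radius $\frac32r_0$ in $u$-manifolds can accumulate, in the $C^1$ sense, only on disks in $\Lambda$ tangent to $E^u$. These lie in unstable leaves. After further shrinking, Lemma~\ref{lem:cover} with $t=r_0$ therefore gives $J_{n_0+n}\le\frac12J_n$. Thus $J_n\le C\rho^n$.

To prove (ii), foliate a neighborhood of fixed size of the center of $B$ by $u$-manifolds that are parallel planes in a chart. Put $n=\min(i,j)$. We may assume that $n$ exceeds a given constant, by dropping boundedly many factors of $W(i,j)$. On each plane apply Lemma~\ref{lem:cover} with zero potential and $t=C\eps$. The integral of $W(i,j)^s$ over the part of the plane in $B$ is then at most $C(\eps+\lambda_0^n)^{\dim E^u}J_{|i-j|}$. Fubini's theorem gives (ii).

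Finally, for small $\eta$ the attractor of an admissible $g$ in $U_0$ lies in $U$, and has a splitting contained in the cones. By (i), the functions $\psi_n^{cu}$ and $\psi_n^{cs}$ of $g$ are at most $\frac1n(\Sigma_n\log a+C)$ and $\frac1n(\Sigma_n\log b+C)$. Together with $J_n\le C\rho^n$, this gives $\theta(g)\ge s$.
\end{proof}

\subsection{Integration by parts along orbits}\label{ssec:ibp}

Let $g_{j,t}$, $0\le j<N$, be admissible maps that are jointly $C^2$ in $(t,x)$. The points $x_j$ are now functions of $(t,x_0)$. Fix smooth bundles $\hat E$ and $\hat F$ near $\overline U$ that approximate $E^{cu}$ and $E^{cs}$ and lie in the corresponding cones. We look for $v_j\in T_{x_j}M$ with
\begin{equation}\label{bvp}
v_{j+1}=Dg_{j,t}(x_j)v_j+\partial_tg_{j,t}(x_j),\qquad v_0\in\hat E,\quad v_N\in\hat F .
\end{equation}

We compute near a given $(t,x_0)$, using charts from a fixed finite atlas around $x_0,\dots,x_N$. Write $\hat E=\ker\mathsf p$ and $\hat F=\ker\mathsf q$, where $\mathsf p,\mathsf q$ are smooth matrix functions of full row rank. Define a square matrix $\cL$ of size $d(N+1)$ by
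\[
\cL v=\big(\mathsf p(x_0)v_0,\ (v_{j+1}-Dg_{j,t}(x_j)v_j)_{0\le j<N},\ \mathsf q(x_N)v_N\big).
\]
We number the components of $\cL v$ from $0$ to $N+1$, and attach the last one to time $N$. Then \eqref{bvp} reads $\cL v=\mathsf X$, where $\mathsf X=(0,(\partial_tg_{j,t}(x_j))_j,0)$.

The spaces $E_j=D^{0\to j}\hat E$ and $F_j=D^{N\to j}\hat F$ lie in the cones. So they are complementary, and the associated projections $\pi_j^E,\pi_j^F$ are uniformly bounded. Given $w$, lift $w_0$ and $-w_{N+1}$ to tangent vectors using bounded right inverses of $\mathsf p$ and $\mathsf q$, and call the lifts $w_0$ and $w_{N+1}$ again. The solution of $\cL v=w$ is
\[
v_i=\sum_{j\le i}D^{j\to i}\pi^F_jw_j-\sum_{j>i}D^{j\to i}\pi^E_jw_j .
\]
By Proposition~\ref{prop:moment}(i), the blocks of $\cL^{-1}$ therefore satisfy
\begin{equation}\label{green}
\|(\cL^{-1})_{ij}\|\le CW(i,j),\qquad\text{where }W(i,N+1):=W(i,N).
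\end{equation}
Apart from their smoothness, this is the only property of $\hat E$ and $\hat F$ that we shall use.

Thus \eqref{bvp} has a unique solution, and $Y(t,x_0)=v_0$ is a $C^1$ vector field on $U$. The derivation $\cD=\partial_t+Y$ satisfies $\cD x_j=v_j$ for all $j$. If $\Psi(t,x_0)$ is $C^1$ and compactly supported in $x_0\in U$, the divergence theorem gives
\begin{equation}\label{ibp}
\frac d{dt}\int\Psi\,dm=\int(\cD+\dv Y)\Psi\,dm .
\end{equation}
The derivative of $Y$ may be exponentially large in $N$, but its trace is not. To see this, define a matrix $\cB$ of the same shape as $\cL$ by
\[
\cB\xi=\Big(-D\mathsf p[\xi_0]v_0,\ \big(D^2g_{j,t}(\xi_j,v_j)+D\partial_tg_{j,t}\,\xi_j\big)_{0\le j<N},\ -D\mathsf q[\xi_N]v_N\Big).
\]

\begin{lemma}\label{lem:div}
If $e^h$ is the density of $m$ in the chart at $x_0$, then $\dv Y=\tr(\cL^{-1}\cB)+Dh(x_0)v_0$.
\end{lemma}

\begin{proof}
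Let $\iota\xi=(D^{0\to j}\xi)_j$ and $\mathsf ev=v_0$. Differentiating $\cL v=\mathsf X$ in $x_0$ gives $DY=\mathsf e\cL^{-1}\cB\iota$. Hence $\tr DY=\tr(\cB\iota\mathsf e\cL^{-1})$. The $i$-th component of $(I-\iota\mathsf e)\cL^{-1}w$ is $\sum_{1\le j\le i}D^{j\to i}w_j$. So $\cB(I-\iota\mathsf e)\cL^{-1}$ is strictly block lower triangular, and its trace is zero. Thus $\tr DY=\tr(\cB\cL^{-1})$.
\end{proof}

The first consequence is a first order estimate whose constant does not depend on $N$.

\begin{prop}\label{prop:first}
Let $t$ range over $[0,1]$. Let $\Phi(x_0,\dots,x_N)$ be a $C^1$ function with $|\Phi|\le1$, compactly supported in $x_0\in U$. Suppose that $M_j\ge1$, $e_j$ and $e_j'$ satisfy
\[
\|g_{j,t}\|_{C^2}\le M_j,\quad |\partial_{x_j}\Phi|\le M_j,\quad \|\partial_tg_{j,t}\|_{C^0}\le e_j,\quad\|\partial_tg_{j,t}\|_{C^1}\le e'_j ,
\]
where for $j=N$ only the derivative of $\Phi$ along $\hat F$ needs to be bounded. Put
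\[
Z=\sum_{i,j}M_iW(i,j)e_j+\sum_je'_j,
\]
and let $B_t$ be the set of $x_0$ whose orbit lies in the support of $\Phi$. Then $I(t)=\int\Phi(x_0,\dots,x_N)\,dm(x_0)$ satisfies
\[
|I(1)-I(0)|\le C\sup_t\int_{B_t}\min\{1,Z\}\,dm .
\]
\end{prop}

\begin{proof}
By \eqref{green}, $\sum_iM_i|v_i|\le CZ$, and so $|\cD\Phi|\le CZ$. The trace in Lemma~\ref{lem:div} involves only the blocks $(\cL^{-1})_{00}$ and $(\cL^{-1})_{j,j+1}$, which are bounded. Hence $|\dv Y|\le CZ$. Also $|\cD\log W(i,j)|\le C\sum_l|v_l|\le CZ$, so $|\cD Z|\le CZ^2$.

Let $\zeta:\R\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. By \eqref{ibp}, the derivative of $\int\zeta(Z)\Phi\,dm$ is at most $C\int_{B_t\cap\{Z\le2\}}Z\,dm$ in absolute value. The rest of $I(t)$ is at most $m(B_t\cap\{Z\ge1\})$ in absolute value.
\end{proof}

For higher derivatives, the point is that each one costs only one power of the weights $W$. This is what makes the final exponent sharp.

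\begin{prop}\label{prop:higher}
Let $k\ge s$ be an integer and $0<s'<s$. Suppose that the maps $(t,x)\mapsto g_{j,t}(x)$ are uniformly bounded in $C^{k+1}$, for $t$ in a fixed interval. Let $\psi,\chi,\varphi\in C^k(M)$, with $\psi$ compactly supported in $U$. Then, for $0\le i_0\le N$, the function
\[
I(t)=\int\psi(x_0)\chi(x_{i_0})\varphi(x_N)\,dm(x_0)
\]
satisfies $\|I\|_{C^{s'}}\le CN^C$, with $C$ independent of $N$ and $i_0$.
\end{prop}

\begin{proof}
Write $\lesssim$ for an inequality up to a factor $CN^C$. Put
\[
z_i=\sum_{j=0}^NW(i,j),\qquad Z=\sum_{i=0}^Nz_i,\qquad z_{N+1}=z_N .
\]
Since $ab\le1$, we have $W(i,j)W(j,l)\le W(i,l)$ for all $i,j,l$. Hence $W(i,j)z_j\le z_i$. In particular, $z_i/z_{i+1}$ is bounded above and below. Also $1\le z_i\le Z$.

At a given point $(t,x_0)$, use the norm $\|w\|_*=\max_i|w_i|/z_i$ and the associated operator norm. By \eqref{green}, $\|\cL^{-1}\|_*\lesssim1$. A block matrix supported within distance one of the diagonal has norm at most $C$ times that of its largest block.

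We claim that $\|\cD^nv\|_*\lesssim Z^n$ for $0\le n<k$. Suppose that this holds for all orders below $n$. Since $\cD x_j=v_j$, we get $|\cD^lx_j|\lesssim Z^l$ for $1\le l\le n$. By the chain rule, $|\cD^l[u(t,x_j)]|\lesssim Z^l$ for every function $u$ bounded in $C^l$. Hence $\|\cD^l\cL\|_*\lesssim Z^l$ and $\|\cD^l\mathsf X\|_*\lesssim Z^l$ for $0\le l\le n$. Differentiating $\cL\cL^{-1}=I$ gives $\|\cD^l(\cL^{-1})\|_*\lesssim Z^l$. The claim now follows from $v=\cL^{-1}\mathsf X$.

Consequently $|\cD^nx_j|\lesssim Z^n$ for $1\le n\le k$, and $\|\cD^n\cB\|_*\lesssim Z^{n+1}$ for $n<k$. A trace is at most the dimension times any operator norm, so Lemma~\ref{lem:div} gives
\[
|\cD^n\dv Y|\lesssim Z^{n+1}\qquad(n<k).
\]
Moreover, $\log W(i,j)$ is a sum of at most $N$ smooth functions of single points $x_l$. Thus $|\cD^nW(i,j)|\lesssim Z^nW(i,j)$, and $|\cD^nZ|\lesssim Z^{n+1}$ for $n\le k$.

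Take a dyadic partition of unity $\sum_{p\ge0}\zeta(2^{-p}z)=1$ on $[1,\infty)$, with $\zeta$ supported in $[\frac12,2]$. Let $I_p$ be the integral $I$ with the factor $\zeta(2^{-p}Z)$ inserted. By Proposition~\ref{prop:moment}(ii), the part of the support of $\psi$ where $Z\ge2^{p-1}$ has volume $\lesssim2^{-ps}$. Applying \eqref{ibp} $n$ times, we obtain
\[
|I_p^{(n)}|\lesssim2^{p(n-s)}\qquad(0\le n\le k).
\]
By interpolation, $\|I_p\|_{C^{s'}}\lesssim2^{p(s'-s)}$, and this is summable in $p$.
\end{proof}

\subsection{Regular measures}\label{ssec:regular}

Put
\[
\bar s=\min\{s,1\},\qquad\beta=\alpha\bar s .
\]
Fix a compact neighborhood $K\subset U$ of $\Lambda$ with $f(K)\subset\operatorname{int}K$. Choose small neighborhoods $\cU\subset\cU_1$ of $f$, and a small $\delta_0>0$, as follows. For $x\in K$ and $\eps\le\delta_0$, the maps of $\cU_1$ send the support of $S_\eps\delta_x$ into $K$. A map of $\cU$ followed by at most two noise maps of size at most $\delta_0$ belongs to $\cU_1$. All noise sizes below are at most $\delta_0$.

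\begin{lemma}\label{lem:one}
There is $c>0$ with the following property. Let $g_0,\dots,g_{N-1},g_l'\in\cU_1$, where $0\le l<N$. Let $x\in K$, $\eps\ge e^{-cl}$ and $0\le i_0\le N$. Then replacing $g_l$ by $g'_l$ changes $\int\chi(x_{i_0})\varphi(x_N)\,d(S_\eps\delta_x)(x_0)$ by at most
\[
C\,d_{C^1}(g_l,g_l')^\beta\,\|\chi\|_{C^1}\big(\|\varphi\|_{C^0}+e^{-c(N-l)}\|\varphi\|_{C^1}\big).
\]
\end{lemma}

\begin{proof}
Put $\delta=d_{C^1}(g_l,g'_l)$ and $w_j=e^{c|j-l|}$, and normalize the last two factors of the bound to be $1$. Let $\Phi=\eps^d\kappa_\eps(x,x_0)\chi(x_{i_0})\varphi(x_N)$. Then $|\Phi|\le C$ and $|\partial_{x_j}\Phi|\le Cw_j$. Moreover $\Phi$ vanishes unless $x_0$ is in a ball $B$ of radius $C\eps$ about $x$.

If $e^{-c}\ge\lambda_0$, then $\lambda_0^j/\eps\le w_j$. By Proposition~\ref{prop:moment}(ii) and Jensen's inequality, there is $\bar\rho<1$, independent of $c$, such that for every admissible sequence
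\begin{equation}\label{avgW}
\frac1{m(B)}\int_BW(i,j)^{\bar s}\,dm\le C\bar\rho^{|i-j|}w_{\min(i,j)}^d .
\end{equation}

Let $\gamma=(d+2)/\beta$ and $\tau_{p,j}=2^{-p}\delta w_j^{-\gamma}$ for $p\ge0$. Let $\mathbf g^p$ be the sequence obtained by smoothing each $g_j$ at scale $\tau_{p,j}$. Define $\mathbf g'^p$ in the same way from the modified sequence. Consider the segment from $\mathbf g^p$ to $\mathbf g^{p+1}$, or from $\mathbf g'^p$ to $\mathbf g'^{p+1}$, or, for $p=0$, from $\mathbf g^0$ to $\mathbf g'^0$. It consists of admissible maps if $\cU_1$ is small. By \eqref{mollify}, Proposition~\ref{prop:first} applies to it with
\[
e_j=C\tau_{p,j},\qquad e_j'=C\tau_{p,j}^\alpha,\qquad M_j=C\tau_{p,j}^{\alpha-1}w_j .
\]
We have $\min\{1,Z\}\le Z^{\bar s}$, and $z\mapsto z^{\bar s}$ is subadditive. Using \eqref{avgW} and $w_i\le e^{c|i-j|}w_j$, we get
\[
\frac1{m(B)}\int_BZ^{\bar s}\,dm\le C(2^{-p}\delta)^\beta\sum_{i,j}\big(\bar\rho\,e^{c(d+\gamma+1)}\big)^{|i-j|}\,w_j^{d+1-\beta\gamma}.
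\]
The exponent of $w_j$ is $-1$. If $c$ is small, the sum is therefore bounded independently of $N$ and $l$. So the integral in the statement changes by at most $C(2^{-p}\delta)^\beta$ along the segment. As $p\to\infty$, the smoothed sequences converge to the two given ones. Summing over $p$ finishes the proof.
\end{proof}

Let $n(\eps)=\lceil c^{-1}\log(1/\eps)\rceil$. Define the set $\cR$ of \emph{regular} measures to be the weak* closed convex hull of the measures
\[
(g_{n-1}\circ\dots\circ g_0)_*S_\eps\delta_x,\qquad x\in K,\quad n>n(\eps),\quad g_j\in\cU_1,\quad g_{n-1}\in\cU .
\]
For $g\in\cU$, the set $\cR$ is invariant under $g_*$ and $g_*S_\delta$. It also contains $\Delta(g)$. Indeed, it contains $\Pi_gS_\eps\sigma$ for every probability $\sigma$ on $K$. Take for $\sigma$ the normalized volume on the part of one basin that lies in $K$, and let $\eps\to0$.

\begin{cor}\label{cor:regular}
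Let $\nu\in\cR$.
\begin{enumerate}
\item If one map in a sequence from $\cU$ is replaced by another map of $\cU$ at $C^1$ distance $\delta$, then $\int\chi(x_{i_0})\varphi(x_N)\,d\nu(x_0)$ changes by at most $C\delta^\beta\|\chi\|_{C^1}\|\varphi\|_{C^1}$.
\item Let $g\in\cU$, $l\ge0$, and let $S'$ be $S_\delta$ or $S_\delta^2$. Let $\cT$ be an average of push-forwards by compositions of at least $n\ge0$ maps of $\cU_1$. Then
\[
\Big|\int\varphi\,d\big[\cT(S'-I)g_*^l(\chi\nu)\big]\Big|\le C\delta^\beta\|\chi\|_{C^1}\big(\|\varphi\|_{C^0}+e^{-cn}\|\varphi\|_{C^1}\big).
\]
\end{enumerate}
\end{cor}

\begin{proof}
It suffices to treat the measures that generate $\cR$. For these, both statements follow from Lemma~\ref{lem:one}. In (ii), the change consists of composing the preceding map with the noise maps. When $l=0$, the weight $\chi$ is regarded as a function of the point one step earlier.
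\end{proof}

\section{Uniform convergence to the physical measures}\label{sec:rate}

Let $q$ be the number of physical measures of $f$. For $g\in\cU$, write $G=g_*$, $\Pi=\Pi_g$ and $A_T=\frac1T\sum_{j=1}^TG^j$. Corollary~\ref{cor:regular}(ii) has two consequences in total variation. For $\nu\in\cR$ and $S'\in\{S_\delta,S_\delta^2\}$,
\begin{align}
\|S_\eps\cT(S'-I)\nu\|&\le C\delta^\beta&&\text{if $\cT$ has length at least $n(\eps)$},\label{tv1}\\
\|\Pi(S'-I)(\chi\nu)\|&\le C\delta^\beta\|\chi\|_{C^1}&&\text{if $\nu\ll m$ or $\nu\in\Delta(g)$}.\label{tv2}
\end{align}
For \eqref{tv1}, note that the adjoint of $S_\eps$ maps $C^0$ to $C^1$ with norm at most $C/\eps$. For \eqref{tv2}, take $\cT=G^nA_T$, and let $T\to\infty$ and then $n\to\infty$.

\subsection{Qualitative stability}

We first recover the qualitative results of \cite{AV20,Y,MC} in the form that we need.

\begin{lemma}\label{lem:soft}
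For every small $\delta>0$ there are $T\ge1$ and a neighborhood $\cV\subset\cU$ of $f$ in which every $g$ has at most $q$ physical measures. If $g\in\cV$ has exactly $q$, then
\begin{enumerate}
\item they can be numbered so that $|\mu_i(g)-\mu_i(f)|_w\le\delta^2$;
\item for every probability $\sigma$ on $K$, there is $\mu\in\Delta(g)$ with $|A_TS_\delta\sigma-\mu|_w\le2\delta^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The densities of the measures $S_\delta\sigma$ are bounded independently of $\sigma$. For $g=f$, Theorem~\ref{thm:finite} and dominated convergence therefore give $|(A_T-\Pi)S_\delta\sigma|_w\to0$ uniformly in $\sigma$. Fix a large $T$. For all $g$ near $f$, the measure $A_TS_\delta\sigma$ is then within $\delta^2$ of $\Delta(f)$. So (ii) will follow from (i).

For $\mu\in\Delta(g)$, Corollary~\ref{cor:regular}(ii) gives $|A_TS_\delta\mu-\mu|_w\le C\delta^\beta$. Since $\delta$ is arbitrary, $\Delta(g_n)$ can accumulate only on $\Delta(f)$ when $g_n\to f$. Suppose that distinct physical measures $\mu_n,\mu'_n$ of $g_n$ converge to $\mu,\mu'$. By \eqref{tv2},
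\[
2=\|\mu_n-\mu_n'\|\le\|S_\delta(\mu_n-\mu_n')\|+C\delta^\beta .
\]
Letting $n\to\infty$ and then $\delta\to0$, we find $\|\mu-\mu'\|=2$. Now $\Delta(f)$ contains at most $q$ pairwise singular measures, and if there are $q$ of them, they are its vertices. This proves the bound on the number, and (i).
\end{proof}

\subsection{A rate of convergence}

\begin{theorem}\label{thm:rate}
There are a neighborhood $\cV$ of $f$ and polynomials $p_j$, for all large $j$, with the following properties. The coefficients of $p_j$ are nonnegative, sum to $1$, and vanish outside the degrees between $j$ and $Cj^2$. If $g\in\cV$ has $q$ physical measures, $\nu\in\cR$ and $\chi\in C^1(M)$, then
\begin{equation}\label{rate}
\big|p_j(G)(\chi\nu)-\Pi S_{2^{-j}}(\chi\nu)\big|_w\le Cj2^{-\beta j}\|\chi\|_{C^1}.
\end{equation}
In particular, $|p_j(G)\nu-\Pi\nu|_w\le Cj2^{-\beta j}$ if also $\nu\ll m$.
\end{theorem}

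\begin{proof}
Let $\delta$ be small, and take $T$ and $\cV$ from Lemma~\ref{lem:soft}. For small $\eps$ put $n=n(\eps)+1$ and
\[
S=S_\eps,\qquad P=G^nA_TG^n,\qquad R=SPS,\qquad Q=S\Pi S .
\]
The operators $R$ and $Q$ act on signed measures on $K$, with norm $1$ in total variation. We shall show that $Q$ is almost a projection, and that the powers of $R$ approach it.

\emph{Step 1: $\|R-Q\|\le\frac12$.} Let $\sigma$ be a probability on $K$. The measures $\nu=G^nS\sigma$ and $\nu'=A_TS_\delta\nu$ are regular and absolutely continuous. By Lemma~\ref{lem:soft}(ii) and \eqref{smoothing}, there is $\mu\in\Delta(g)$ with $\|S_\delta\nu'-S_\delta\mu\|\le C\delta$.

Write $\approx$ for equality up to $C\delta^\beta$ in total variation, with $C$ independent of $\delta$, $T$ and $\eps$. By \eqref{tv1} and \eqref{tv2} respectively,
\begin{gather*}
R\sigma=SG^nA_T\nu\approx SG^n\nu'\approx SG^nS_\delta\nu'\approx SG^nS_\delta\mu\approx S\mu,\\
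\Pi S\sigma=\Pi\nu\approx\Pi\nu'\approx\Pi S_\delta\nu'\approx\Pi S_\delta\mu\approx\mu .
\end{gather*}
Hence $\|R-Q\|\le C\delta^\beta$. We fix $\delta$ so that this is at most $\frac12$. This also fixes $T$ and $\cV$.

\emph{Step 2: powers of $R$.} With $\sigma$ as before, $PS\sigma$ is regular and $\Pi S\sigma\in\Delta(g)$. Applying \eqref{tv1} and \eqref{tv2} with $S'=S^2$, we obtain
\[
\|QR-Q\|+\|RQ-Q\|+\|Q^2-Q\|\le C\eps^\beta .
\]
In particular $\|QR^j-Q\|\le Cj\eps^\beta$. The identity
\[
R^{j+1}-Q=(R-Q)(R^j-Q)+(RQ-Q^2)+(QR^j-Q)
\]
gives $\|R^{j+1}-Q\|\le\frac12\|R^j-Q\|+Cj\eps^\beta$. Therefore
\[
\|R^j-Q\|\le2^{-j}+Cj\eps^\beta .
\]

\emph{Step 3: removing the noise.} Delete the $j+1$ factors $S$ or $S^2$ from $R^j(\chi\nu)$ one at a time, beginning with the earliest. Corollary~\ref{cor:regular}(ii) gives
\[
|R^j(\chi\nu)-P^j(\chi\nu)|_w\le Cj\eps^\beta\|\chi\|_{C^1}.
\]
By \eqref{smoothing}, $|Q(\chi\nu)-\Pi S(\chi\nu)|_w\le C\eps\|\chi\|_{C^0}$. Now take $\eps=2^{-j}$ and
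\[
p_j(z)=\big(z^{2n}(z+\dots+z^T)/T\big)^j .
\]
Since $n\le Cj$, this proves \eqref{rate}. The last assertion follows from \eqref{tv2}.
\end{proof}

\section{Proof of Theorems~\ref{thmA}, \ref{thmB} and \ref{thmC}}\label{sec:main}

The number $s<\theta(f)$ fixed in Section~\ref{sec:finite} was arbitrary. It therefore suffices to prove the H\"older statements for all exponents below $\beta=\alpha\min\{s,1\}$. For the smoothness statements we take $s<\min\{\theta(f),k\}$, and it suffices to reach all orders below $s$.

\subsection{Proof of Theorem~\ref{thmC}}

Let $\mu$ be a physical measure of $g\in\cV$, and let $\delta=d_{C^1}(f,g)$. Then $\mu\in\cR$ and $\mu=p_j(g_*)\mu$. Replace $g$ by $f$ one map at a time. Corollary~\ref{cor:regular}(i) gives $|\mu-p_j(f_*)\mu|_w\le Cj^2\delta^\beta$. By Theorem~\ref{thm:rate} applied to $f$, the measure $p_j(f_*)\mu$ is within $Cj2^{-\beta j}$ of $\Delta(f)$. Choosing $j=\lceil\log_2(1/\delta)\rceil$, we get the bound $C\delta^\beta\log^2(1/\delta)$. \qed

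\subsection{Proof of Theorem~\ref{thmB}}

The bound on the number of physical measures, and their numbering, come from Lemma~\ref{lem:soft}. Let $\nu=f_*^nS_\delta\sigma$, where $\sigma$ is a probability on $K$ and $n>n(\delta)$. This measure is regular, and it has a $C^k$ density if $f$ is $C^{k+1}$. For a smooth function $\chi$ and $g\in\cC$, consider
\[
I(g)=\int\varphi\,d\,\Pi_g(\chi\,\Pi_g\nu)=\sum_{i=1}^q\nu\big(B(\mu_i(g))\big)\int\chi\,d\mu_i(g)\int\varphi\,d\mu_i(g).
\]
We first show that $I$ has the required regularity. Put $j'=\lceil2j/\beta\rceil$, $\nu_j=p_{j'}(G)\nu$, and
\[
I_j(g)=\int\varphi\,d\,p_j(G)(\chi\nu_j).
\]
By Theorem~\ref{thm:rate}, $|\nu_j-\Pi\nu|_w\le Cj4^{-j}$. Hence $\|S_{2^{-j}}(\chi\nu_j-\chi\Pi\nu)\|\le Cj2^{-j}$ by \eqref{smoothing}. Combining this with \eqref{rate} for $\nu_j$ and with \eqref{tv2} for $\Pi\nu$, we obtain
\begin{equation}\label{approx}
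|I(g)-I_j(g)|\le Cj2^{-\beta j}\|\varphi\|_{C^1}\qquad(g\in\cC).
\end{equation}

By Corollary~\ref{cor:regular}(i), $|I_j(g)-I_j(g')|\le Cj^2d_{C^1}(g,g')^\beta\|\varphi\|_{C^1}$. Choosing $j$ as in the previous proof, we see that $I$ is H\"older with every exponent below $\beta$, with constant at most $C\|\varphi\|_{C^1}$.

Now let $f_t\in\cC$ be a $C^{k+1}$ family, let $\varphi\in C^k$, and let $s''<s'<s$. Proposition~\ref{prop:higher} bounds the $C^{s'}$ norm of $t\mapsto I_j(f_t)$ by $Cj^C$. Interpolating with \eqref{approx}, we find that $I_{j+1}(f_t)-I_j(f_t)$ is exponentially small in $C^{s''}$. Hence $t\mapsto I(f_t)$ is $C^{s''}$.

It remains to recover the individual measures. Take $\nu^i=f_*^nS_\delta\mu_i(f)$. Choose smooth functions $\varphi_1,\dots,\varphi_q,\chi$, and form the $q\times q$ matrices
\[
\mathsf C(g)=\big(\nu^i(B(\mu_l(g)))\big)_{i,l},\quad
\mathsf Y(g)=\Big(\int\varphi_l\,d\mu_i(g)\Big)_{i,l},\quad
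\mathsf D(g)=\operatorname{diag}\Big(\int\chi\,d\mu_i(g)\Big).
\]
By \eqref{tv2}, $\mathsf C(f)$ is close to the identity if $\delta$ is small. We choose the functions so that $\mathsf Y(f)$ is invertible and $\mathsf D(f)$ has distinct diagonal entries.

The entries of $\mathsf{CY}$ and $\mathsf{CDY}$ are functions of the form $I$. So the matrix
\[
\mathsf{CDC}^{-1}=(\mathsf{CDY})(\mathsf{CY})^{-1}
\]
has the required regularity near $f$. Its eigenvalues are simple. The rows of $\mathsf C^{-1}$ are its left eigenvectors, normalized to have sum $1$, because $\mathsf C$ is stochastic. They are therefore analytic functions of this matrix. The theorem now follows from
\[
\mu_i(g)=\sum_l(\mathsf C(g)^{-1})_{il}\,\Pi_g\nu^l . \eqno\qed
\]

\subsection{Proof of Theorem~\ref{thmA}}

Uniqueness, (i) and (ii) are the case $q=1$ of Theorem~\ref{thmB}. For (iii), take $1<s'<s$ and $\nu$ as above. Put $\nu_j=p_{j^3}(f_*)\nu$ and
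\[
F_j(t)=\int\varphi\,d\,p_j((f_t)_*)\nu_j .
\]
By \eqref{rate}, $F_j\to F$ uniformly and exponentially fast. By Proposition~\ref{prop:higher}, $\|F_j\|_{C^{s'}}\le Cj^C$. Interpolation gives $F_j'(0)\to F'(0)$.

Write $p_j(z)=\sum_Nc_{j,N}z^N$. Then $F'_j(0)=\int h_j\,d\nu_j$, where $h_j=\sum_Nc_{j,N}\,\partial_t(\varphi\circ f_t^N)|_{t=0}$. We have $\|h_j\|_{C^1}\le e^{Cj^2}$ and $|\nu_j-\mu_f|_w\le Cj^32^{-\beta j^3}$, so we may replace $\nu_j$ by $\mu_f$ in the limit. By the chain rule and the invariance of $\mu_f$,
\[
F'(0)=\lim_{j\to\infty}\sum_{N\ge j}c_{j,N}\sum_{n=0}^{N-1}\int D(\varphi\circ f^n)X\,d\mu_f . \eqno\qed
\]

\section{Proof of Theorem~\ref{thmD}}\label{sec:examples}

Both examples are skew products with an invariant torus. The perturbation pushes points off the torus by $t$, and a rare event, of probability about $t^\theta$, makes this push visible at unit scale.

\subsection{The base dynamics}

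Let $L=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. Its eigenvalues are $\lambda=(3+\sqrt5)/2$ and $\lambda^{-1}$, with unit eigenvectors $e$ and $e'$. The base map is $L^n$ on $\T^2$, for a large $n$. Let $h(x)=\frac13\cos2\pi x_1$, and put
\[
Q(s)=\lim_{j\to\infty}\frac1j\log\int_{\T^2}\exp\Big(-s\sum_{i<j}h\circ L^{ni}\Big)\,dx .
\]
Up to an additive constant, this is the topological pressure of $-sh$. Since $h(0)\ne\int h$, the function $h$ is not cohomologous to a constant. So $Q$ is strictly convex \cite[Chapter~4]{PP}. Given $\theta>0$, set
\[
A=\exp\big(h+Q(\theta)/\theta\big),\qquad A_j=\prod_{i<j}A\circ L^{ni}.
\]
Since $|Q(\theta)|\le\theta/3$, we have $\frac12<A<2$, and the derivatives of $A$ are bounded independently of $n$. The exponential growth rate of $\int A_j^{-s}dx$ is $Q(s)-sQ(\theta)/\theta$. It is negative for $0<s<\theta$ and positive for $s>\theta$.

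Fix $\ell_0$ such that the stable segments of length $\ell_0$ centered on any unstable segment of length $\ell_0$ cover $\T^2$. Along such a stable segment, $A_j$ varies by a factor at most $C_1$, independent of $j$ and $n$. Hence the growth rate is the same for integrals over these unstable segments. In particular, $A_j\to\infty$ almost everywhere on each unstable line.

\begin{lemma}\label{lem:tail}
Let $J=\lceil C\log(1/t)\rceil$ with $C$ large. Let $E_t$ be the set of $x$ for which there is $j\le J$ with $A_j(x)\le t$ and $A_i(x)\le1$ for all $i\le j$. Then, for each $s>\theta$, $\Leb(E_t)$ is not $O(t^s)$ as $t\downarrow0$.
\end{lemma}

\begin{proof}
Take $\theta<s_1<s_2<\min\{s,\theta+1\}$. Since $\int A_j^{-s_1}dx\to\infty$, the function $\sup_jA_j^{-1}$ is not in $L^{s_1}$. So $\Leb\{\inf_jA_j<t\}\ge t^{s_2}$ along a sequence $t\to0$. The measure of $\{A_j\le1\}$ decays exponentially, so the times $j>J$ contribute at most $\frac12t^{s_2}$.

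Suppose that $A_j(x)\le t$ with $j\le J$, and let $i\in[0,j]$ maximize $A_i(x)$. Then $L^{ni}x\in E_t$. Hence $(J+1)\Leb(E_t)\ge\frac12t^{s_2}$ along the sequence.
\end{proof}

\subsection{The mostly contracting example}

Let $\xi:[-1,1]\to[-\frac14,\frac14]$ be smooth, with $0<\xi'\le1$ and $\xi(y)=y$ for $|y|\le\frac18$. For small $t$ define
\[
f_t(x,y)=\big(L^nx,\ \xi(y)/A(x)+t\big)\qquad\text{on }\T^2\times[-1,1].
\]
Regard $[-1,1]$ as an arc of a circle, and extend $f_t$ to a smooth family of diffeomorphisms of $\T^3$. Take $U_0=\T^2\times(-1,1)$, $E^c=0$, and $E^{cs}$ spanned by $e'$ and $\partial_y$.

Since $\lambda^{-n}<1/A<\lambda^n$, there is a splitting \eqref{splitting}, and $\|Df_0^j|E^{cs}\|\le C/A_j$. On the invariant torus $y=0$ this norm is at least $1/A_j$. Hence $\theta(f_0)=\theta$. Almost every orbit of $f_0$ converges to the torus, so $\Leb\times\delta_0$ is the only physical measure.

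Write $\mu_t=\mu_{f_t}$. Let $\varphi\ge0$ be a smooth function that, on $U_0$, vanishes for $y\le0$ and equals $1$ for $y\ge\frac18$. For $t\le0$, the $j$-th iterate of a point has $y\le1/A_j$. So $\mu_t$ is carried by $\{y\le0\}$, and $F(t)=0$.

For $t>0$, the same argument shows that $\mu_t$ is carried by $\{y\ge0\}$, and then by $\{y\ge t\}$ by invariance. It projects to Lebesgue measure on the base. If $y\ge t$, the $j$-th iterate has $y\ge t/A_j$ until the orbit first reaches $\{y\ge\frac18\}$. For $x\in E_t$ this happens by time $J$. Therefore $(J+1)F(t)\ge\Leb(E_t)$.

A $C^s$ function that vanishes for $t\le0$ is $O(t^s)$. Lemma~\ref{lem:tail} now proves Theorem~\ref{thmD}(i).

\subsection{The mostly expanding example}

Write points near $0$ in a second torus as $y=y_ce+y_se'$, and let $\varrho=10^{-3}$. Choose smooth functions $\zeta$ and $\zeta_1$ of $y$ as follows.
\begin{itemize}
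\item The function $\zeta$ is supported in $\{|y_c|,|y_s|\le2\varrho\}$ and vanishes where $y_c=0$. It equals $y_c$ on $\{|y_c|,|y_s|\le\varrho\}$, and $\partial_{y_c}\zeta\le1$ everywhere.
\item The function $\zeta_1$ has values in $[0,1]$ and support in $\{|y_c|\le2\varrho,\ 12\varrho\le|y_s|\le90\varrho\}$. For $|y_c|\le\varrho$ it depends only on $y_s$, and equals $1$ when $20\varrho\le|y_s|\le80\varrho$.
\end{itemize}
Take $\eps_1\ll\varrho$, and then $n$ large. On $\T^2\times\T^2$ define
\[
f_t(x,y)=\Big(L^nx,\ Ly+\big[(A(x)-\lambda)\zeta(y)+\eps_1\sin(2\pi x_1)\zeta_1(y)+t\big]e\Big).
\]

The line field $E^c=\R(0,e)$ is invariant. The derivative along it is at least $A(x)$, with equality on the torus $y=0$, and is bounded independently of $n$. On the quotient by $E^c$, the derivative has constant eigenvalues $\lambda^n,\lambda^{-n},\lambda^{-1}$, and $\lambda^{-1}<\frac12$. So $f_t$ is a partially hyperbolic diffeomorphism with $\dim E^s=2$, and $E^{cu}$ is spanned by $(e,0)$ and $(0,e)$. As before, $\theta(f_0)=\theta$. In particular $f_0$ is mostly expanding.

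Consider a rectangle $I\times I'$ tangent to $E^{cu}$. For almost every $x\in I$, the set $f_0^j(\{x\}\times I')$ is a segment of irrational slope in a fiber, of length at least $A_j(x)|I'|\to\infty$. Also, $L^{nj}I$ equidistributes. So the iterates of the rectangle become dense. Hence $f_0$ is transitive, and Theorem~\ref{thm:AV} applies. Write $\mu_t=\mu_{f_t}$. The support of $\mu_0$ contains a disk tangent to $E^{cu}$, since $\mu_0$ has positive densities on Pesin unstable manifolds \cite{AV18,AV20}. So $\mu_0$ has full support.

Call \emph{flat} a curve $\xi\mapsto(x+\xi e,\ y+\gamma(\xi)e)$ with $|\gamma^{(i)}|\le C_2\lambda^{-n}$ for $1\le i\le5$. The map $f_t$ stretches the parameter $\xi$ by $\lambda^n$, and the derivatives of its fiber component are bounded independently of $n$. So, for a suitable $C_2$ and all large $n$, images of flat curves are flat. Strong unstable leaves obey the same bound on the slope. Put
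\[
O_\delta=\{(x,y):\ |y_c|\le\delta,\ 3\varrho\le|y_s|\le11\varrho\}.
\]
The term containing $\zeta_1$ is there only to ensure the following estimate.

\begin{lemma}\label{lem:window}
For small $t$, the part of a flat curve with $0\le\xi\le1$ that $f_t^2$ maps into $O_\delta$ has length at most $C\delta^{1/4}$. Moreover $\mu_t(O_\delta)\le C\delta^{1/4}$.
\end{lemma}

\begin{proof}
We may assume that $\delta$ is small and that this part is nonempty. Then the curve and its first image lie in $|y_c|\le\varrho$. The coordinate $y_s$ is constant on the curve, with $|y_s|\in\lambda^2[3\varrho,11\varrho]\subset[20\varrho,80\varrho]$. So the coordinate $y_c$ of the second image is
\[
\Gamma(\xi)=\lambda^2\gamma(\xi)+\lambda\eps_1\sin(\omega\xi+c_1)+c_2\eps_1\sin(\lambda^n\omega\xi+c_3)+c_4,
\]
where $\omega\ne0$ is fixed and $0\le c_2\le1$.

In $\Gamma+(\lambda^n\omega)^{-2}\Gamma''$ the second sine cancels. The first two derivatives of this function are $O(\lambda^{-n})$-close to those of $\lambda\eps_1\sin(\omega\xi+c_1)$. For large $n$, it follows that $\max_{1\le i\le4}|\Gamma^{(i)}|$ has a uniform positive lower bound. With $n$ fixed, $\Gamma'$ is bounded in $C^4$. We can therefore cut $[0,1]$ into boundedly many intervals, on each of which one derivative of order at most $4$ is bounded away from zero. Van der Corput's sublevel set estimate gives the first claim.

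Volume is an average of straight segments in the direction $(e,0)$, and their iterates are flat. Hence $m(f_t^{-N}O_\delta)\le C\delta^{1/4}$ for all $N\ge2$. Averaging in $N$, with $2\delta$ in place of $\delta$, gives the second claim.
\end{proof}

From now on $\theta<1$. We first exhibit a discontinuous observable with a large response. Let
\[
u(y)=1_{\{y_c>0\}}\,\chi_1(y_c)\chi_2(y_s),
\]
where $\chi_1,\chi_2$ are smooth with values in $[0,1]$. We take $\chi_1=1$ near $0$ with support in $[-\varrho,\varrho]$, and $\chi_2=1$ on $[-3\varrho,3\varrho]$ with support in $[-4\varrho,4\varrho]$. Put $\varphi_*=u\circ f_0-u$, so that $\int\varphi_*\,d\mu_0=0$.

\begin{lemma}\label{lem:flux}
For each $s>\theta$, $\int\varphi_*\,d\mu_t$ is not $O(t^s)$ as $t\downarrow0$.
\end{lemma}

\begin{proof}
Let $V_t=\{0<y_c\le t,\ |y_s|\le\varrho\}$. By invariance of $\mu_t$,
\begin{equation}\label{flux}
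-\int\varphi_*\,d\mu_t=\int\big(u(y)-u(y-te)\big)\,d\mu_t\ge\mu_t(V_t)-Ct .
\end{equation}
Put $\varrho'=\varrho/C_1$. Call $(x,y)$ \emph{good} if $-\varrho'<y_c<0$, $|y_s|<\varrho$, and the stable segment of length $\ell_0$ centered at $x$ meets $E_t$. For a good point there is $j\le J$ with $A_j(x)\le C_1t$ and $A_i(x)\le C_1$ for $i\le j$.

Where $|y_c|,|y_s|\le\varrho$, the dynamics is $y_c\mapsto A(x)y_c+t$. Until $y_c$ becomes positive, its value at time $i\in[1,j]$ is at least $t-\varrho'A_i(x)$. This bound exceeds $-\varrho$, and it is positive for $i=j$. So every good point enters $V_t$ by time $J$.

The open set $\{-\frac23\varrho'<y_c<-\frac13\varrho',\ |y_s|<\varrho\}$ has $\mu_t$-measure bounded below, since $\mu_t\to\mu_0$. For large $n$, the unstable arc $0\le\xi\le\ell_0$ starting at any of its points stays in $\{-\varrho'<y_c<0,\ |y_s|<\varrho\}$. On this arc, the good points have length at least $\Leb(E_t)/C$. Now $\mu_t$ is a Gibbs $u$-state, and $\xi$ is stretched by a constant factor. So $\mu_t$ is invariant under translation in $\xi$ along unstable leaves. It follows that the good set has measure at least $\Leb(E_t)/C$.

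Hence $J\mu_t(V_t)\ge\Leb(E_t)/C$. Since $\theta<1$, the lemma follows from \eqref{flux} and Lemma~\ref{lem:tail}.
\end{proof}

Next we smooth $\varphi_*$. The map $f_0$ sends the hypersurface $\{y_c=0,\ |y_s|\le11\varrho\}$ into itself and preserves its sides. Since $4\lambda<11$, its image contains the discontinuities of $u$. So $\varphi_*$ is smooth away from this hypersurface, and near it
\[
\varphi_*=1_{\{y_c>0\}}\big(\chi_2(y_s/\lambda)-\chi_2(y_s)\big).
\]
Define $\varphi_\delta$ by replacing the indicator here with a smooth step function of $y_c/\delta$. Then $\varphi_\delta$ is smooth, $\|\varphi_\delta\|_{C^k}\le C_k\delta^{-k}$, and $\varphi_\delta=\varphi_*$ outside $O_\delta$.

\begin{lemma}\label{lem:local}
For $0<s<\theta$, small $t>0$, and small $\delta\ge t^4$,
\[
\Big|\int(\varphi_*-\varphi_\delta)\,d(\mu_t-\mu_0)\Big|\le Ct+Ct^s\delta^{1/4}\log^4(1/t).
\]
\end{lemma}

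\begin{proof}
By Lemma~\ref{lem:window}, we may replace $\varphi_*-\varphi_\delta$ by $\phi=\varphi_{t^4}-\varphi_\delta$, at a cost $Ct$. Fix a regular measure $\psi m$ with smooth density. We have $\|\phi\|_{C^1}\le Ct^{-4}$. So Theorem~\ref{thm:rate}, with $j$ a large multiple of $\log(1/t)$, reduces the problem, at a further cost $Ct$, to bounding
\[
\int\psi\,(\phi\circ f_t^N-\phi\circ f_0^N)\,dm\qquad\text{for }2\le N\le C\log^2(1/t).
\]

Apply Proposition~\ref{prop:first} to the family $f_{t't}$, $0\le t'\le1$. Take $\hat E=E^{cu}$, and let $\hat F$ be spanned by $(e',0)$ and $(0,e')$. This $\hat F$ is transverse to $E^{cu}$, so boundedly many backward iterates bring it into the $cs$-cone. Thus \eqref{green} remains valid.

The function $\phi$ is supported in $O_\delta$, and its derivative along $\hat F$ is bounded independently of $t$ and $\delta$. We may therefore take $M_j=C$ and $e_j=e'_j=Ct$. The integral is then at most
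\[
Ct^s\sup_{t'}\sum_{i,j}\int_{f_{t't}^{-N}O_\delta}W(i,j)^s\,dm .
\]
Write $m$ as an average of straight segments of length $\lambda^{-n(N-2)}$ in the direction $(e,0)$. On each of them $W(i,j)$ varies by a bounded factor, and the image at time $N-2$ is a flat curve of unit $\xi$-length. By Lemma~\ref{lem:window} and Proposition~\ref{prop:moment}(ii), each of the at most $(N+1)^2$ terms is bounded by $C\delta^{1/4}\int W(i,j)^s\,dm\le C\delta^{1/4}$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thmD}]
Fix a small $t_0>0$. For $l\ge1$, consider the set of $\varphi\in C^\infty(\T^4)$ with
\[
\Big|\int\varphi\,d(\mu_t-\mu_0)\Big|\le l\,t^{\theta+1/l}\qquad\text{for all }0<t<t_0 .
\]
It is closed, convex and symmetric. It suffices to show that it has empty interior.

Otherwise it contains a neighborhood of $0$. Then, for some $k\ge1$ and all smooth $\varphi$,
\[
\Big|\int\varphi\,d(\mu_t-\mu_0)\Big|\le Ct^{\theta+1/l}\|\varphi\|_{C^k}.
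\]
Apply this to $\varphi_\delta$ with $\delta=t^{1/(2kl)}$, which gives the bound $Ct^{\theta+1/(2l)}$. Then apply Lemma~\ref{lem:local} with $s>\theta-1/(8kl)$. Together these give $\int\varphi_*\,d\mu_t=O(t^{s'})$ for some $s'>\theta$, contrary to Lemma~\ref{lem:flux}.
\end{proof}

\end{document}
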